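# The Bethe–Sommerfeld conjecture for bounded potentials and bilinear restriction estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bethe–Sommerfeld conjecture asserts that a periodic Schrödinger operator in dimension $d\ge2$ has finitely many spectral gaps. For general lattices and $d\geq4$, the published proofs require a smooth, or many times differentiable, potential. We prove the conjecture for every bounded periodic potential and every lattice in dimensions up to six. We cut the Fermi sphere along random hyperplanes and regard the potential as a bilinear form between the pieces. The main new ingredient is an $L^2$ bilinear restriction estimate which remains valid when each piece carries a rough potential.

## 1. Introduction

Let $\Gamma\subset\mathbb R^d$ be a lattice, let $\Gamma^*=\{n: n\cdot\ell\in2\pi\mathbb Z \text{ for all }\ell\in\Gamma\}$, and let $\mathcal O$ be a fundamental cell of $\Gamma^*$. Let $V=\sum_{m\in\Gamma^*}V_me^{im\cdot x}$ be real and bounded. The operator $H=-\Delta+V$ is a direct integral of the operators
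$$(H(k)u)_n=|n+k|^2u_n+\sum_{n'}V_{n-n'}u_{n'},\qquad u\in\ell^2(\Gamma^*).$$
Their eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$ are continuous and $\Gamma^*$-periodic in $k$. The range of $\lambda_j$ is the $j$-th *band*, and the spectrum of $H$ is the union of the bands [RS, §XIII.16].

*The Bethe–Sommerfeld conjecture.* The conjecture says that the bands cover a half-line when $d\ge2$. It was proved for $d=2$ by Popov and Skriganov [PoS] and by Dahlberg and Trubowitz [DT]. Skriganov treated $d=3$ [S1] and rational lattices in higher dimensions [S2]. For $d=4$ and smooth $V$ it is due to Helffer and Mohamed [HM]; see also Parnovski and Sobolev [PS2]. Parnovski [P] proved it for smooth $V$ in all dimensions. Veliev's approach [V] assumes $V\in H^s_{loc}$ with $s$ exponentially large in $d$, namely $s\ge7370$ when $d=6$.

Much less is known without smoothness. Karpeshina [K] allowed non-smooth and singular potentials when $d=3$. The theorem of Parnovski and Sobolev [PS1] on bounded perturbations of $(-\Delta)^l$ requires $4l>d+1$, which means $d=2$ for the Laplacian. We know of no published result covering all bounded potentials on a general lattice in any dimension $d\ge4$.

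*The counting function.* Write $\lambda=\rho^2$ and
$$N(\lambda,k)=\#\{j:\lambda_j(k)\le\lambda\},\qquad c_\ell(\lambda)=\int_{\mathcal O}e^{i\ell\cdot k}N(\lambda,k)\,dk,\quad \ell\in\Gamma .$$
If $\lambda$ lies in a gap, then $N(\lambda,\cdot)$ is constant, so $c_\ell(\lambda)=0$ for $\ell\ne0$. For $V=0$ we denote these quantities by $N_0$ and $c^0_\ell$. With $\mathcal J_\nu$ the Bessel function,
$$c^0_\ell(\lambda)=\int_{|\xi|\le\rho}e^{i\ell\cdot\xi}d\xi=(2\pi\rho/|\ell|)^{d/2}\mathcal J_{d/2}(\rho|\ell|),\tag{1.1}$$
which is typically of size $\rho^{(d-1)/2}$. Following [DT, PS1, PS2], we show that $V$ cannot cancel this oscillation. A direct comparison of $N$ with $N_0$ gives an error of order $\rho^{d-3}$, up to logarithms. In dimension six this is too large by a factor $\rho^{1/2}$.

*Bilinear estimates.* In the Calderón problem, Haberman and Tataru [HT] measured a rough potential in spaces weighted by the symbol of the operator, and averaged over the free parameters. Ham, Kwon and Lee [HKL] treated the potential as a bilinear form on functions with frequencies near a sphere. They divided pairs of caps into transversal, neighboring and antipodal ones, applied bilinear restriction estimates to separated pairs, and averaged over rotations and dilations. We carry this strategy over to the Fermi sphere $|\xi|=\rho$.

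The energy is now fixed, so we average over the quasi-momentum in place of dilations. Only the $L^2$ bilinear estimate is needed, not Tao's theorem. However, the interactions inside a cap are too strong to be discarded. We keep them in the unperturbed operator, and so must prove the bilinear estimate in the presence of a rough potential. Our main result is as follows.

**Theorem 1.1.** *Let $3\le d\le6$. Let $\epsilon=0$ if $d\ne5$, and let $\epsilon>0$ if $d=5$. There are an absolute constant $\kappa$, and constants $c,C>0$ depending only on $\Gamma$ and $\epsilon$, with the following property. If $V$ is real, bounded and $\Gamma$-periodic, and $\lambda\ge C(1+\|V\|_\infty)^\kappa$, then at least $c\lambda^{\frac{d-1}4-\epsilon}$ bands contain the interval*
$$\big[\lambda-c\lambda^{\frac{3-d}4-\epsilon},\ \lambda+c\lambda^{\frac{3-d}4-\epsilon}\big].$$
*In particular, the spectrum of $-\Delta+V$ has finitely many gaps.*

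The case $d=6$ is the point of the paper; the lower dimensions come with the same proof. Since the threshold is polynomial in $\|V\|_\infty$, some unbounded potentials are also covered.

**Corollary 1.2.** *There is $p_0<\infty$ such that, for $3\le d\le 6$ and every real $\Gamma$-periodic $V\in L^{p_0}_{loc}$, the spectrum of $-\Delta+V$ contains a half-line.*

Both statements follow from the next estimate.

**Theorem 1.3.** *Let $3\le d\le6$, $V_0=0$, $M=1+\|V\|_\infty$ and $\rho\ge CM^2$. Then, for all $\ell\in\Gamma$,*
$$|c_\ell(\lambda)-c_\ell^0(\lambda)|\le C(1+|\ell|)^7(M\log\rho)^{\kappa}\rho^{\frac{10d-21}{16}},$$
*where $\kappa$ is absolute and $C$ depends only on $\Gamma$.*

For $d=6$ the exponent is $39/16$, while that of the main term is $40/16$. We do not settle the problem for $d\ge7$. Our bound for the cost of even one cut is $\rho^{d-4}$, which equals the main term when $d=7$.

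Several tools below are borrowed. Lemma 2.1 is a form of the Birman–Schwinger principle. Complex quasi-momenta go back to Thomas [T], and our use of them is a variant of spectral averaging [CH]. Lemma 2.3 is the usual almost analytic extension. For random hyperplane tessellations see [PV]. Reductions to blocks in frequency space are central in [P], where the blocks follow the resonances of a trigonometric polynomial.

*Organization of the paper.* Section 2 contains the basic lemmas. In Section 3 we decompose the Fermi sphere and prove the bilinear estimates. In Section 4 the decomposition is chosen by averaging over rotations. Section 5 contains the two key comparisons of counting functions, and Section 6 the proofs of the results above.

*Notations.* In Sections 2–5 we work under the hypotheses of Theorem 1.3.

- $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $\Gamma$. We write $X\lessapprox Y$ if $X\lesssim(M\log\rho)^\kappa Y$ for an absolute $\kappa$.
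- $\|\cdot\|_2$ and $\|\cdot\|_3$ are Schatten norms, and $n_-(A)$ is the number of nonpositive eigenvalues of $A$.
- We fix nonnegative $\chi,\psi\in C_c^\infty(B)$, $B=\{|k|<R\}$, with $\sum_{n\in\Gamma^*}\chi(\cdot+n)=1$ and $\psi=1$ on $\operatorname{supp}\chi$. All real $k$ below satisfy $|k|\le4R$.
- $E_n(k)=(n+k)\cdot(n+k)-\lambda$, also for complex $k$, and $p(\xi)=||\xi|^2-\lambda|+\rho^{-2}$.
- For $Q\subset\Gamma^*$, $\Pi_Q$ is the projection onto $\ell^2(Q)$ and $V_{QQ'}=\Pi_QV\Pi_{Q'}$. On $\ell^2(Q)$ we set $E_Q(k)=\operatorname{diag}E_n(k)$ and $A_Q(k)=E_Q(k)+V_{QQ}$. Since $V_0=0$, we have $A_{\{n\}}=E_n$.

## 2. Eigenvalue counting and $L^2$ bilinear restriction estimates

### 2.1. Comparison of counting functions

**Lemma 2.1.** *Let $A$ be self-adjoint, bounded below and with compact resolvent, and let $Au_j=a_ju_j$ in an orthonormal basis. Let $Su_j=(|a_j|+\theta_j)^{1/2}u_j$ with $\theta_j>0$. Suppose $W$ is bounded and self-adjoint, and $S^{-1}WS^{-1}=K_1+K_2$ with $K_1,K_2$ self-adjoint and $\|K_1\|\le1/4$. Then*
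$$|n_-(A+W)-n_-(A)|\le\#\{j:|a_j|\le\theta_j\}+16\|K_2\|_2^2.$$

*Proof.* At most $r=16\|K_2\|_2^2$ eigenvalues of $K_2$ exceed $1/4$ in modulus. Hence $|\langle Wu,u\rangle|\le\frac12\|Su\|^2$ on a subspace of codimension at most $r$ of the form domain. Within this subspace, the form of $A+W$ is positive on the span of the $u_j$ with $a_j>\theta_j$, and negative on the span of those with $a_j<-\theta_j$. The min-max principle gives
$$\#\{a_j<-\theta_j\}-r\le n_-(A+W)\le\#\{a_j\le\theta_j\}+r.\qquad\square$$

### 2.2. The bilinear estimate for the sphere

Let $L=\rho^{9/16}$ and $\mathcal S=\{n\in\Gamma^*:||n|-\rho|\le L\}$. For $n,n'\in\mathcal S$ put
$$I(n,n')=|V_{n-n'}|^2\int_B\frac{dk}{p(n+k)\,p(n'+k)}.$$

**Lemma 2.2.** *For $1\le r\le\rho/2$,*
$$\sum_{n,n'\in\mathcal S}|n-n'|\,I(n,n')\lessapprox\rho^{d-3},\tag{2.1}$$
$$\sum_{n,n'\in\mathcal S,\ |n+n'|\le r}I(n,n')\lessapprox r^{d-3}\rho^{-1}.\tag{2.2}$$

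*Proof.* Fix $m=n'-n\ne0$, and let $\xi^\perp$ be the component of $\xi$ orthogonal to $m$. Use the variables $x=|\xi|^2$, $x'=|\xi+m|^2$ and $\vartheta=\xi^\perp/|\xi^\perp|$. Then
$$d\xi=\frac{|\xi^\perp|^{d-3}}{4|m|}\,dx\,dx'\,d\vartheta .$$
Consequently the integral of $1/(p(\xi)p(\xi+m))$ over $\{|\xi|,|\xi+m|\le2\rho,\ |\xi^\perp|\le\sigma\}$ is $O(\sigma^{d-3}|m|^{-1}\log^2\rho)$.

Take $\xi=n+k$ and $\sigma=2\rho$, and use $\sum|V_m|^2\le M^2$. This gives (2.1). In (2.2) we have $|m|\ge\rho$ and $|\xi^\perp|\le|\xi+m/2|\lesssim r$. $\square$

### 2.3. Complex quasi-momenta

**Lemma 2.3.** *Let $\mathcal I$ be an interval, $g\in C_c^\infty(\mathcal I)$, and let $F$ be holomorphic near $\mathcal I+i[0,1]$. For $1\le r\le6$,*
$$\Big|\int gF\,ds\Big|\lesssim\sum_{j\le r+1}\int_{\mathcal I}\int_0^1|g^{(j)}(s)|\,t^r|F(s+it)|\,dt\,ds.$$

*Proof.* Let $\widetilde g(s+it)=\beta(t)\sum_{j\le r}g^{(j)}(s)(it)^j/j!$, where $\beta$ is smooth, equals $1$ near $0$ and vanishes near $1$. Then $|\bar\partial\widetilde g|\lesssim t^r\sum_{j\le r+1}|g^{(j)}(s)|$. Apply Stokes' theorem to $\widetilde gF$. $\square$

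**Definition 2.1.** Let $Q\subset\Gamma^*$ be finite and $\gamma>0$. Let $k(s)$, $s\in\mathcal I$, be a real polynomial curve of degree at most two, and put $a_n(s)=E_n(k(s))$. The curve is *$\gamma$-outgoing* for $Q$ if, for all $n\in Q$ and $s\in\mathcal I$,
$$a_n'(s)\ge\gamma,\qquad|a_n^{(j)}(s)|\le2\gamma\quad(j=2,3,4).$$
It is *$\gamma$-incoming* if the first condition is replaced by $a_n'(s)\le-\gamma$.

**Lemma 2.4.** *Let $k(s)$ be $\gamma$-outgoing for $Q$, and let $h>0$. Then $G=(A_Q(k(s+it))+ih)^{-1}$ exists for $s\in\mathcal I$ and $0\le t\le1$. For $t>0$, with $\mathbf p=\operatorname{diag}p(n+k(s))$,*
$$\|G\|\le\frac2{\gamma t},\qquad|a_n(s+it)+ih|\gtrsim|a_n(s)|+\gamma t+h,\tag{2.3}$$
$$\|\mathbf p^{1/2}G\,\mathbf p^{1/2}\|\lesssim M^2t^{-1}\max\{1,\gamma^{-1}\}.\tag{2.4}$$
*If $Q$ is a single point and $h\ge\rho^{-2}$, the left side of (2.4) is $O(1)$. The same assertions hold for incoming curves, with $ih$ replaced by $-ih$.*

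*Proof.* Put $\alpha_n=a_n(s+it)+ih$. Taylor's formula gives
$$\operatorname{Im}\alpha_n\ge h+\gamma t/2,\qquad|\operatorname{Re}\alpha_n-a_n(s)|\le2\gamma t.$$
Since $V_{QQ}$ is self-adjoint, this proves invertibility, (2.3), and the assertion about single points.

Let $\Lambda=\operatorname{diag}(\alpha_n+i)$ and $U=V_{QQ}-i$. Then $G=(\Lambda+U)^{-1}$, so
$$G=\Lambda^{-1}-\Lambda^{-1}U\Lambda^{-1}+\Lambda^{-1}UGU\Lambda^{-1}.$$
Now (2.4) follows from $|\alpha_n+i|\gtrsim1+|a_n(s)|$ and (2.3). For incoming curves the signs of the imaginary parts are reversed. $\square$

By *the lines in the direction $v$* we mean the curves $k=z+sv$, where $z\perp v$ and $|z|,|sv|\le2R$. To estimate an integral over $B$ along these lines, we apply Lemma 2.3 in $s$ and then integrate in $z$.

## 3. Bilinear estimates in the presence of the potential

### 3.1. Primary decomposition

Set
$$J=\lceil\rho^{3/8}\rceil,\quad D=C_1\rho^{5/8}\log\rho,\quad\eta=\frac{128M^2}{\rho L},\quad\eta'=\rho^{-1/2},\quad\mu_0=\frac{C_2L}\rho .$$
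The constants $C_1,C_2$ depend only on $\Gamma$ and are chosen below. We have $\rho^{-2}\le\eta\le\eta'$ and $D^2/\rho\le L\le D/4$.

Given unit vectors $e_1,\dots,e_J$, define
$$\mu(n)=\max_j\,(1-|n\cdot e_j|).$$
We partition $\mathcal S$ into *cells* of two kinds.

- A point $n$ with $\mu(n)\ge0$ lies in one of the slabs $|\xi\cdot e_j|\le1$. It forms a cell by itself, called a *singleton*. The singleton is *bad* if $\mu(n)<\mu_0$ and *good* otherwise.
- The remaining points are grouped according to the signs of $n\cdot e_1,\dots,n\cdot e_J$. The resulting classes are called *blocks*.

In this section we assume that
$$\text{every block has diameter at most }D.\tag{3.1}$$
For each cell $Q$, let $\omega_Q$ be the unit vector in the direction of one of its points. Then
$$|n+k-\rho\,\omega_Q|\le3D,\qquad n\in Q.\tag{3.2}$$
In particular, the lines in the direction $\omega_Q$ are $\rho$-outgoing for $Q$, and the lines in the direction $\omega_Q/\rho$ are $1$-outgoing.

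As in [HKL], there are three types of pairs $Q\ne Q'$:

- *neighboring*, if $\rho|\omega_Q-\omega_{Q'}|\le10D$;
- *antipodal*, if $\rho|\omega_Q+\omega_{Q'}|\le10D$;
- *transversal*, otherwise.

Put $\theta_Q=\eta'$ if $Q$ is a bad singleton, and $\theta_Q=\eta$ for all other cells. Let $S_Q=(|A_Q|+\theta_Q)^{1/2}$. We shall compare the symmetric quantities
$$\mathcal B(Q,Q')=\int\psi\,\|S_Q^{-1}V_{QQ'}S_{Q'}^{-1}\|_2^2\,dk,\qquad I(Q,Q')=\sum_{n\in Q,\,n'\in Q'}I(n,n').$$
If both cells are singletons, the definitions give
$$\mathcal B(Q,Q')\lesssim I(Q,Q').\tag{3.3}$$

In general, the integrand of $\mathcal B$ is $\psi\operatorname{Tr}(S_Q^{-2}V_{QQ'}S_{Q'}^{-2}V_{Q'Q})$, which is monotone in $S_Q^{-2}$ and in $S_{Q'}^{-2}$. Let $P_h(x)=h/(x^2+h^2)=-\operatorname{Im}(x+ih)^{-1}$. Since $\|A_Q\|\le\rho^2$,
$$S_Q^{-2}\lesssim\sum_hP_h(A_Q),\tag{3.4}$$
where $h$ runs over the $O(\log\rho)$ numbers $2^j\eta\le4\rho^2$, $j\ge0$.

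### 3.2. Estimates for the transversal and neighboring cases

**Proposition 3.1.** *Let $Q$ be a block, and let $Q'\ne Q$ be a block or a good singleton. Put $\mu=1$ if $Q'$ is a block, and $\mu=\mu(n')$ if $Q'$ is the singleton $\{n'\}$. If the pair is not antipodal, then*
$$\mathcal B(Q,Q')\lessapprox\mu^{-1}I(Q,Q').$$

*Proof.* For $h,h'\ge\eta$ set
$$T_\pm=\int\psi\operatorname{Tr}\big[(A_Q+ih)^{-1}V_{QQ'}(A_{Q'}\pm ih')^{-1}V_{Q'Q}\big]dk.$$
Then
$$\int\psi\operatorname{Tr}\big[P_h(A_Q)V_{QQ'}P_{h'}(A_{Q'})V_{Q'Q}\big]dk=\tfrac12\operatorname{Re}(T_--T_+).$$
By (3.4), it suffices to show that $|T_\pm|\lessapprox\mu^{-1}I(Q,Q')$.

Suppose that a neighborhood of $B$ has coordinates $k=k(s,z)$ whose derivatives are bounded and whose Jacobian is comparable to $1$. Suppose that the $s$-curves are $\gamma$-outgoing for $Q$. For $Q'$, suppose they are $\gamma$-outgoing when we consider $T_+$, and $\gamma$-incoming when we consider $T_-$. Finally, suppose $\mu/2\le\gamma\le1$.

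For fixed $z$, the trace in $T_\pm$ is then a holomorphic function $F(s)$. Insert $\mathbf p^{1/2}\mathbf p^{-1/2}$ on both sides of each resolvent. Lemma 2.4 and the inequality $|\operatorname{Tr}(XYX'Y^*)|\le\|X\|\|X'\|\|Y\|_2^2$ give
$$|F(s+it)|\lessapprox\frac1{\mu t^2}\sum_{n\in Q,\,n'\in Q'}\frac{|V_{n-n'}|^2}{p(n+k(s,z))\,p(n'+k(s,z))}.$$
Only one factor $\mu^{-1}$ appears, because $\mu<1$ only if $Q'$ is a single point. Now apply Lemma 2.3 with $r=2$ and with $g$ equal to $\psi$ times the Jacobian. Integration in $z$ gives the required bound. It remains to find the coordinates. Write $\omega=\omega_Q$ and $\omega'=\omega_{Q'}$.

*The term $T_+$.* Let $v=(\omega+\omega')/|\omega+\omega'|$. The pair is not antipodal, so $\rho\omega\cdot v=\rho\omega'\cdot v>5D$. By (3.2), the lines in the direction $v$ are $1$-outgoing for both cells.

*The term $T_-$, transversal case.* Let $v=(\omega-\omega')/|\omega-\omega'|$. Then $\rho\omega\cdot v=-\rho\omega'\cdot v>5D$. The lines in the direction $v$ are $1$-outgoing for $Q$ and $1$-incoming for $Q'$.

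*The term $T_-$, neighboring case.* There are a unit vector $e$ and $b\in[0,1]$ such that
$$n\cdot e-b\ge\mu/2\quad(n\in Q),\qquad n'\cdot e-b\le-\mu/2\quad(n'\in Q').\tag{3.5}$$
Indeed, if $Q'$ is a block, choose $j$ for which the signs of the two blocks differ, and take $b=0$. If $Q'$ is the singleton $\{n'\}$, choose $j$ with $|n'\cdot e_j|=1-\mu$, and take $b=1-\mu/2$. In both cases take $e=\pm e_j$, with the sign for which $n\cdot e>1$ on $Q$.

Straight lines in the direction $e$ do not suffice, since the variation of $k\cdot e$ may exceed the gap in (3.5). We bend them along the sphere, setting
$$k(s,z)=z+se-\Big(bs+\frac{s^2}2\Big)\frac\omega\rho,\qquad z\perp e,\quad|z|,|s|\le2R.$$
This map differs from an isometry by $O(1/\rho)$, together with all its derivatives. So it gives admissible coordinates near $B$.

Let $n\in Q\cup Q'$ and $\xi=n+k(s,z)$. Then $|\xi-\rho\omega|\le13D$ and $||\xi|-\rho|\le2L$. Since $D^2/\rho\le L$,
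$$\frac{\xi\cdot\omega}\rho=\frac{|\xi|^2+\rho^2-|\xi-\rho\omega|^2}{2\rho^2}=1+O(L/\rho).$$
Also $\xi\cdot e=n\cdot e+s+O(1/\rho)$. Therefore
$$a_n'=2\xi\cdot\Big(e-(b+s)\frac\omega\rho\Big)=2(n\cdot e-b)+O(L/\rho),$$
$$a_n''=2|\partial_sk|^2-\frac{2\xi\cdot\omega}\rho=O(L/\rho).$$
The third and fourth derivatives are $O(1/\rho)$.

We fix $C_2$ so large that all these errors are at most $\mu_0/2$. Since $\mu\ge\mu_0$, (3.5) shows that the curves are $\frac\mu2$-outgoing for $Q$ and $\frac\mu2$-incoming for $Q'$. $\square$

### 3.3. Estimates for the antipodal case

An antipodal pair has no common outgoing direction. We then move only one of the cells, at a price. The same estimate will handle the bad singletons.

**Proposition 3.2.** *If $Q$ is a block and $Q'$ is any other cell, then*
$$\mathcal B(Q,Q')\lessapprox\theta_{Q'}^{-1}I(Q,Q').\tag{3.6}$$
*Moreover, for every cell $Q$,*
$$\int\psi\operatorname{Tr}\mathbf 1_{[-\eta,\eta]}(A_Q)\,dk\lessapprox\eta\sum_{n\in Q}\int_B\frac{dk}{p(n+k)}.\tag{3.7}$$

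*Proof.* We have $1+E_{Q'}^2\le3M^2(1+A_{Q'}^2)$. The square root is operator monotone and $\theta_{Q'}\le1$. Hence
$$S_{Q'}^{-2}\lesssim M\theta_{Q'}^{-1}(1+E_{Q'}^2)^{-1/2}.$$
The right side is diagonal. Fix $n'\in Q'$ and let $f=(V_{n-n'})_{n\in Q}$. By (3.4), it suffices to prove
$$\Big|\int\psi\,(1+E_{n'}^2)^{-1/2}\big\langle(A_Q+ih)^{-1}f,f\big\rangle dk\Big|\lessapprox\sum_{n\in Q}I(n,n').\tag{3.8}$$

Use the lines in the direction $\omega_Q/\rho$. Along them the derivatives of $E_{n'}$ are $O(1)$. So $g=\psi(1+E_{n'}^2)^{-1/2}$ and its first two derivatives are $O(\mathbf 1_B/p(n'+k))$. By (2.4) with $\gamma=1$, the inner product in (3.8), evaluated at $s+it$, is
$$\lessapprox t^{-1}\sum_{n\in Q}\frac{|V_{n-n'}|^2}{p(n+k(s))}.$$
Lemma 2.3 with $r=1$ yields (3.8).

For (3.7), note that $\mathbf 1_{[-\eta,\eta]}\le2\eta P_\eta$. Argue along the same lines with $g=\psi$ and $F=\operatorname{Tr}(A_Q+i\eta)^{-1}$. $\square$

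## 4. Average over rotation

We now choose $e_1,\dots,e_J$. In the following sums $n$ and $n'$ range over $\mathcal S$:
$$X_1=\sum_{n,n'\text{ in different cells}}I(n,n'),\qquad X_2=\sum_{n}\sum_{n'\text{ good}}\frac{I(n,n')}{\mu(n')},$$
$$X_3=\sum_n\sum_{n'\text{ bad}}I(n,n'),\qquad X_4=\#\{n\text{ bad}:||n|-\rho|\le R+1\}.$$

**Proposition 4.1.** *There are unit vectors $e_1,\dots,e_J$ for which (3.1) holds and*
$$X_1+X_2\lessapprox J\rho^{d-4},\qquad X_3\lessapprox J\mu_0\rho^{d-4},\qquad X_4\lesssim J\mu_0\rho^{d-2}.$$

*Proof.* Choose the $e_j$ independently and uniformly on $\mathbb S^{d-1}$. The signs of $n\cdot e_j$ and $n'\cdot e_j$ differ with probability $\angle(n,n')/\pi$.

If $n,n'\in\mathcal S$ and $|n-n'|>D$, then $\angle(n,n')\ge D/(4\rho)$. Such points lie in the same block with probability at most
$$\exp\Big(-\frac{JD}{4\pi\rho}\Big)\le\rho^{-C_1/(4\pi)}.$$
There are $O(\rho^{2d})$ pairs. With $C_1=4\pi(2d+1)$, condition (3.1) fails with probability $O(1/\rho)$.

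Since $d\ge3$, the density of $n\cdot e_j$ is $O(1/\rho)$. Thus
$$\mathbb P(0\le\mu(n)\le t)\lesssim Jt/\rho,\qquad0<t\le1.$$
Dyadic summation gives
$$\mathbb E\big[\mu(n)^{-1}\mathbf 1_{\{\mu(n)\ge\mu_0\}}\big]\lesssim J\rho^{-1}\log\rho .$$
If distinct points $n,n'$ lie in different cells, then one of them is a singleton or one of their signs differs. Since $|n-n'|\gtrsim1$, this has probability $O(J|n-n'|/\rho)$.

These three bounds and (2.1) show that the expectations of $X_1,X_2,X_3$ satisfy the asserted estimates. So does the expectation of $X_4$, because $O(\rho^{d-1})$ lattice points satisfy $||n|-\rho|\le R+1$. Markov's inequality completes the proof. $\square$

## 5. Key estimates

Fix the vectors given by Proposition 4.1. Define the decoupled operator and its counting function by
$$A(k)=\bigoplus_{Q}A_Q(k)\ \oplus\ \operatorname{diag}(E_n(k))_{n\notin\mathcal S},\qquad\widetilde N(k)=n_-(A(k)).$$
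The cells do not depend on $k$. The function $\widetilde N$ is not periodic, and we use it only on $B$.

### 5.1. Removing the interactions between cells

**Proposition 5.1.** *We have*
$$\int\psi\,|N(\lambda,k)-\widetilde N(k)|\,dk\lessapprox\rho^{\frac{10d-21}{16}}.$$

*Proof.* Apply Lemma 2.1 with $A=A(k)$ and $W=H(k)-\lambda-A(k)$. Take $S=S_Q$ on each cell, and $S=(|E_n|+\eta)^{1/2}$ for $n\notin\mathcal S$. Set
$$K_1=S^{-1}(V-\Pi_{\mathcal S}V\Pi_{\mathcal S})S^{-1},\qquad K_2=\sum_{Q\ne Q'}S_Q^{-1}V_{QQ'}S_{Q'}^{-1}.$$
Outside $\mathcal S$ we have $|E_n|\ge\rho L/2$. Hence $\|K_1\|\le2M(2/(\eta\rho L))^{1/2}=1/4$.

We first count the small eigenvalues. By (3.7), the blocks and good singletons contribute $\lessapprox\eta\rho^{d-2}$ after integration against $\psi$. For a bad singleton, the set $\{k\in B:|E_n|\le\eta'\}$ has measure $O(\eta'/\rho)$, and it is empty unless $||n|-\rho|\le R+1$. These singletons therefore contribute $O(X_4\eta'/\rho)$.

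Next,
$$\int\psi\|K_2\|_2^2\,dk=\sum_{Q\ne Q'}\mathcal B(Q,Q').$$
We divide this sum into four parts.

- Pairs of singletons contribute $\lesssim X_1$, by (3.3).
- Pairs of a block and a bad singleton contribute $\lessapprox X_3/\eta'$, by (3.6).
- The remaining non-antipodal pairs contribute $\lessapprox X_1+X_2$, by Proposition 3.1.
- In the remaining antipodal pairs, all points satisfy $|n+n'|\le16D$. By (3.6) and (2.2), these pairs contribute $\lessapprox\eta^{-1}D^{d-3}\rho^{-1}$.

By Proposition 4.1, the total is
$$\lessapprox\eta\rho^{d-2}+J\mu_0\eta'\rho^{d-3}+\frac{J\mu_0}{\eta'}\rho^{d-4}+J\rho^{d-4}+\frac{D^{d-3}}{\eta\rho}.$$
Each of the first four terms is $\lessapprox\rho^{d-57/16}$, and the last is $\lessapprox\rho^{(10d-21)/16}$. Finally, $16d-57\le10d-21$ because $d\le6$. $\square$

### 5.2. The counting function of the decoupled operator

Within a block, all waves travel in nearly the same direction. After integration against a smooth function of $k$, this makes the potential a perturbation of relative size $1/\rho$.

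**Proposition 5.2.** *Let $\ell\in\Gamma$, and let $\varphi(k)$ be $\chi(k)\cos(\ell\cdot k)$ or $\chi(k)\sin(\ell\cdot k)$. Then*
$$\Big|\int\varphi\,\big(\widetilde N(k)-N_0(\lambda,k)\big)dk\Big|\lessapprox(1+|\ell|)^7\rho^{d-57/16}.$$

*Proof.* The difference $\widetilde N-N_0$ is the sum of $n_-(A_Q)-n_-(E_Q)$ over the blocks. For a block $Q$, real $k$, $h>0$ and $0\le u\le1$, put
$$f(u)=\operatorname{Tr}\log(E_Q+uV_{QQ}+ih),\qquad G_u=(E_Q+uV_{QQ}+ih)^{-1},$$
with the principal branch of the logarithm. The determinants of $A_Q$ and $E_Q$ are nonzero polynomials in $k$. Hence, boundedly and for almost every $k$,
$$\lim_{h\to0}\operatorname{Im}\,(f(1)-f(0))=\pi\big(n_-(A_Q)-n_-(E_Q)\big).$$
Since $V_0=0$, we have $f'(0)=\operatorname{Tr}(G_0V_{QQ})=0$. Taylor's formula gives
$$f(1)-f(0)=-\frac12\sum_{n,n'\in Q}\frac{|V_{n-n'}|^2}{(E_n+ih)(E_{n'}+ih)}+\int_0^1(1-u)^2\operatorname{Tr}(G_uV_{QQ})^3du.\tag{5.1}$$

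*The remainder.* Use the lines in the direction $\omega_Q$, which are $\rho$-outgoing. Lemma 2.4 applies equally to the potential $uV$. At $s+it$, the bounds (2.3) give
$$\|G_u\|\le\frac2{\rho t},\qquad\|G_0\|_3^3\lesssim t^{-3}\sum_{n\in Q}(|a_n(s)|+\rho)^{-3}.$$
From $G_u=G_0(1-uV_{QQ}G_u)$ and Hölder's inequality we obtain
$$|\operatorname{Tr}(G_uV_{QQ})^3|\lesssim M^6t^{-6}\sum_{n\in Q}(|a_n(s)|+\rho)^{-3}.$$
Apply Lemma 2.3 with $r=6$ and sum over the blocks. Uniformly in $h$, the remainders contribute
$$\lessapprox\|\varphi\|_{C^7}\int_{|\xi|\le2\rho}\frac{d\xi}{(||\xi|^2-\lambda|+\rho)^3}\lesssim(1+|\ell|)^7\rho^{d-4}.$$

*The second order term.* For $n,n'\in\Gamma^*$ with $0<|n-n'|\le D$, let
$$Z(n,n')=\lim_{h\to0}\operatorname{Im}\int\frac{\varphi(k)\,dk}{(E_n+ih)(E_{n'}+ih)}.$$
We must bound the sum of $|V_{n-n'}|^2Z(n,n')$ over the pairs lying in a common block. We first sum over all pairs with $0<|n-n'|\le D$, and then subtract the extra ones.

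Put $m=n'-n$ and $\lambda_u=\lambda-u(1-u)|m|^2$, so that $\lambda_u\ge\lambda/2$. We use the identities
$$\frac1{xx'}=\int_0^1\frac{du}{((1-u)x+ux')^2},\qquad(1-u)E_n+uE_{n'}=|n+um+k|^2-\lambda_u,$$
the first for $\operatorname{Im}x,\operatorname{Im}x'>0$. Since $\operatorname{Im}(x+i0)^{-2}=\pi\delta'(x)$, the limit exists and
$$Z(n,n+m)=\pi\int_0^1\!\!\int\varphi(k)\,\delta'\big(|n+um+k|^2-\lambda_u\big)\,dk\,du.$$
Only finitely many $n$ contribute. Summing over $n$ and using $\sum_n\chi(\cdot+n)=1$, we get
$$\Big|\sum_{n\in\Gamma^*}Z(n,n+m)\Big|\le\pi\sup_u|(c^0_\ell)''(\lambda_u)|.$$
By (1.1) and the differentiation rule for Bessel functions, $(c_\ell^0)''(x)$ is a dimensional constant times
$$x^{\nu}y^{-\nu}\mathcal J_\nu(y),\qquad\nu=\tfrac d2-2,\quad y=|\ell|\sqrt x .$$
The function $y^{-\nu}\mathcal J_\nu(y)$ is bounded, because $\nu\ge-1/2$. So the sum over all pairs is $O(M^2\rho^{d-4})$.

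It remains to estimate the pairs that do not lie in a common block. By its definition, $Z(n,n')=0$ unless $E_n$ or $E_{n'}$ vanishes somewhere in $B$. By symmetry we may assume that $E_n$ does, so $||n|-\rho|\le R$. The lines in the direction $n/|n|$ are $\rho$-outgoing for $\{n,n'\}$. Thus (2.3) and Lemma 2.3 with $r=2$ give
$$|Z(n,n')|\lesssim\|\varphi\|_{C^3}\int_B\frac{dk}{(|E_n|+\rho)(|E_{n'}|+\rho)}.$$
If $n'\in\mathcal S$, then $n$ and $n'$ lie in different cells. These pairs contribute $\lesssim\|\varphi\|_{C^3}X_1$.

If $n'\notin\mathcal S$, the last integral is $O(\rho^{-2}L^{-1})$. For each $m$ there are $O(\rho^{d-1})$ choices of $n$. These pairs contribute $\lesssim\|\varphi\|_{C^3}M^2\rho^{d-3}/L$.

Both $X_1$ and $\rho^{d-3}/L$ are $\lessapprox\rho^{d-57/16}$, and the proof is complete. $\square$

## 6. Proofs of the main results

### 6.1. Proof of Theorem 1.3

By periodicity,
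$$c_\ell(\lambda)-c_\ell^0(\lambda)=\int\chi(k)e^{i\ell\cdot k}\big(N(\lambda,k)-N_0(\lambda,k)\big)dk.$$
Write $N-N_0=(N-\widetilde N)+(\widetilde N-N_0)$ and apply Propositions 5.1 and 5.2. $\square$

### 6.2. Proof of Theorem 1.1

Subtracting the mean of $V$ shifts the spectrum by at most $\|V\|_\infty$ and at most doubles the norm of $V$. So we may assume $V_0=0$. We may also assume $\epsilon\le1/100$. Constants may now depend on $\epsilon$.

We claim that for every large $\rho$ there is $\ell\in\Gamma\setminus\{0\}$ such that
$$|\ell|\lesssim\rho^{\epsilon/2},\qquad|c^0_\ell(\lambda)|\gtrsim\rho^{\frac{d-1}2-2\epsilon}.\tag{6.1}$$
Bounds of this kind are known from [DT, PS1], and we include the short argument. By (1.1), for a constant $c_d>0$,
$$c_\ell^0(\lambda)=c_d\,\rho^{\frac{d-1}2}|\ell|^{-\frac{d+1}2}\Big(\cos\Big(\rho|\ell|-\frac{(d+1)\pi}4\Big)+O\Big(\frac1{\rho|\ell|}\Big)\Big).$$

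If $d\ne5$, the periodic functions $\cos(x-\frac{(d+1)\pi}4)$ and $\cos(2x-\frac{(d+1)\pi}4)$ have no common zero. Hence, for a fixed $\ell_0\ne0$, one of $\ell_0$ and $2\ell_0$ satisfies (6.1).

If $d=5$, take independent $\ell_0,\ell_1\in\Gamma$ and put $q(x)=|\ell_0+x\ell_1|$. Fix $r\ge2$ with $1/(r+1)\le\epsilon/2$. Expanding $q$ at infinity shows that its $r$-th difference satisfies
$$\Delta^rq(j)=b_r\,j^{-r-1}(1+O(1/j)),\qquad b_r\ne0.$$
So there is an integer $j$, comparable to $\rho^{1/(r+1)}$, with $\rho|\Delta^rq(j)|\in[\pi/3,2\pi/3]$. One of the numbers $\rho q(j),\dots,\rho q(j+r)$ must then have distance at least $2^{-r}$ from $\pi\mathbb Z$. The corresponding lattice vector satisfies (6.1). This proves the claim.

For this $\ell$, the error in Theorem 1.3 is
$$\lesssim(M\log\rho)^\kappa\rho^{-1/16}\cdot\rho^{\frac{d-1}2-2\epsilon}.$$
The first factor is as small as we wish once $\rho$ exceeds a large constant times a fixed power of $M$. Then $|c_\ell(\lambda)|\gtrsim\rho^{\frac{d-1}2-2\epsilon}$.

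Let $\overline N(\lambda)=c_0(\lambda)/|\mathcal O|$ be the mean of $N(\lambda,\cdot)$. Since $|c_\ell|\le2\int_{\mathcal O}(N-\overline N)_+\,dk$, we obtain
$$\max_kN(\lambda,k)\ge\overline N(\lambda)+c'\rho^{\frac{d-1}2-2\epsilon}.\tag{6.2}$$

Put $t=c\rho^{\frac{3-d}2-2\epsilon}$. Theorem 1.3 with $\ell=0$ gives
$$\overline N(\lambda+t)-\overline N(\lambda-t)\lesssim t\rho^{d-2}+(M\log\rho)^\kappa\rho^{\frac{10d-21}{16}}.$$
For small $c$ and large $\rho$, this is a small multiple of $\rho^{\frac{d-1}2-2\epsilon}$. Apply (6.2) at $\lambda-t$, and use $\min_kN(\lambda+t,k)\le\overline N(\lambda+t)$. We find $k_1,k_2$ with
$$N(\lambda-t,k_1)-N(\lambda+t,k_2)\gtrsim\rho^{\frac{d-1}2-2\epsilon}.$$
If $N(\lambda+t,k_2)<j\le N(\lambda-t,k_1)$, then $\lambda_j(k_1)\le\lambda-t$ and $\lambda_j(k_2)>\lambda+t$. By continuity, the $j$-th band contains $[\lambda-t,\lambda+t]$. $\square$

### 6.3. Proof of Corollary 1.2

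Let $\lambda$ be large and $\sigma=1/(2\kappa)$, where $\kappa\ge1$ is as in Theorem 1.1. Split $V=V'+V''$ with $V'=V\mathbf 1_{\{|V|\le\lambda^\sigma\}}$. Let $H'(k)$ and $\lambda_j'(k)$ correspond to $V'$.

Theorem 1.1 applies to $V'$, with $\epsilon=1/100$ if $d=5$. It provides $j,k_1,k_2$ such that
$$\lambda_j'(k_1)=\lambda-\lambda^{-1},\qquad\lambda'_j(k_2)=\lambda+\lambda^{-1}.$$

Take $p_0=3+9/\sigma$. On the torus $\mathbb R^d/\Gamma$,
$$\|V''\|_{L^3}^3\le\lambda^{-9}\|V\|_{L^{p_0}}^{p_0}.$$
Since $H^1\subset L^3$ for $d\le6$, Hölder's inequality gives the form bound
$$\pm V''\le C_V\lambda^{-3}\big(H'(k)+\lambda^\sigma+1\big),\qquad k\in\mathcal O.$$
By the min-max principle, $|\lambda_j(k_i)-\lambda_j'(k_i)|\le C_V'\lambda^{-2}$ for $i=1,2$. Hence $\lambda_j(k_1)<\lambda<\lambda_j(k_2)$, and $\lambda$ belongs to the spectrum of $-\Delta+V$. $\square$
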